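\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{thlmw}{Theorem}
\renewcommand{\thethlmw}{LMW}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\eop}{\hfill$\square$\medskip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Rational points with independent denominators\\ near planar curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
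Let $f$ be a $C^{(3)}$ function with non-vanishing Schwarzian
derivative. Huxley studied the number of rational points $(a/b,c/d)$
with $b,d\le Q$ and $|f(a/b)-c/d|<\delta/Q^2$. The expected order is
$\delta Q^2$, and his upper bounds exceed it by a power of $1/\delta$.
We prove the expected asymptotic formula, with a power saving, for
$Q^{-\kappa}\le\delta\le1$, where $\kappa>0$ is an absolute constant.
We also show that the points are well spread along the curve. This
gives a complete Khintchine type theorem on planar curves for
approximation with independent denominators, with two arbitrary
approximating functions. Near the critical exponent we obtain the
corresponding Hausdorff measure law and dimension formula.
\end{abstract}

\section{Introduction}

\subsection{Background: two ways of measuring a rational point}

Let $I$ be a compact interval and let $\cC_f:=\{(x,f(x)):x\in I\}$ be
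the graph of a smooth function. A rational point of the plane is
usually measured by the common denominator of its coordinates. In that
setting the points near $\cC_f$ are well understood. If $f''\neq0$ and
$Q^{-1+\ve}\le\delta\le1$, then the number of points $(p_1/q,p_2/q)$
with $q\le Q$ within $\delta/Q$ of the curve has order $\delta Q^2$.
The upper bound is due to Vaughan \& Velani \cite{VV}, following Huxley
\cite{H1}. The lower bound is due to Beresnevich, Dickinson \& Velani
\cite{BDV}, and Huang \cite{Hua} obtained an asymptotic formula. These
estimates underlie the metric theory of approximation on planar curves
developed in \cite{BDV,BV,VV}.

The other natural choice is to let each coordinate keep its own
denominator. From now on all fractions are reduced and have positive
denominators, and the \emph{height} of the point $(a/b,c/d)$ is
$$
h:=\max\{b,d\}\,.
$$
Approximation in the ambient space with respect to this height was
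investigated by Fishman \& Simmons \cite{FS}. Near a curve, the objects
of interest are
$$
\cR_f(Q,\delta,I):=\Big\{\Big(\frac ab,\frac cd\Big):\ b,d\le Q,\ \
\frac ab\in I,\ \ \Big|f\Big(\frac ab\Big)-\frac cd\Big|<\frac{\delta}{Q^2}\Big\},
\qquad N_f(Q,\delta,I):=\#\cR_f(Q,\delta,I)\,.
$$
Farey fractions of order $Q$ are $Q^{-2}$--separated, so trivially
$N_f(Q,\delta,I)\ll Q^2$ for $\delta\le1$. Their density is
$3Q^2/\pi^2$. If the Farey sequence and its image under $f$ behave
independently, we should therefore have
\begin{equation}\label{guess}
N_f(Q,\delta,I)\ \sim\ \frac{18}{\pi^4}\,|I|\,\delta\,Q^2\,.
\end{equation}
The theory for common denominators does not help here. The common
denominator can be as large as $Q^2$, and the resulting estimate is
worse than the trivial one.

Formula (\ref{guess}) fails for small $\delta$ when $f$ is a M\"obius
map with integer coefficients, because the curve itself then carries
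$\gg Q^2$ of our points. The role of curvature is thus taken over by
the Schwarzian derivative. Put
$$
E_f:=\{x:\ 2f'(x)f'''(x)=3f''(x)^2\}\,.
$$
We call $f\in C^{(3)}(I)$ \emph{admissible} on $I$ if $f'$ has no zero
in $I$ and $E_f\cap I=\emptyset$. If $f$ is admissible, so are $-f$ and
the inverse function of $f$.

\subsection{Approximation with independent denominators on curves}

Huxley studied $N_f(Q,\delta,I)$ in a series of papers, see in
particular \cite{H2,H3}. His upper bounds have a leading term of the
shape $\delta^\theta Q^2$ with a fixed $\theta<1$. For fixed $\delta$
and analytic $f$, the question falls within the circle of ideas of the
equidistribution theorems of Shah \cite{Sh} and Yang \cite{Y}. Those
rest on Ratner's theorem and provide no rate. We are not aware of any
earlier bound of the expected order, upper or lower, in which $\delta$
tends to zero at a specified rate.

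\medskip

\noindent{\bf Problem 1\,:} For admissible $f$, is $\delta Q^2$ the true
order of $N_f(Q,\delta,I)$ when $\delta\to0$ as $Q\to\infty$? Does
(\ref{guess}) hold?

\medskip

There is an accompanying metric question. By an \emph{approximating
function} we mean a positive, non-increasing function on $[1,\infty)$.
Given two such functions, let $\cW(\psi_1,\psi_2)$ be the set of
$(x,y)\in\R^2$ such that
\begin{equation}\label{system}
\Big|x-\frac ab\Big|<\frac{\psi_1(h)}{h}\,,\qquad
\Big|y-\frac cd\Big|<\frac{\psi_2(h)}{h}\,,\qquad h=\max\{b,d\}\,,
\end{equation}
holds for infinitely many rational points $(a/b,c/d)$.

\medskip

\noindent{\bf Problem 2\,:} For which $\psi_1,\psi_2$ is
$\cC_f\cap\cW(\psi_1,\psi_2)$ a null subset of $\cC_f$, and for which is
it of full measure?

\medskip

We solve Problem 2 completely whenever $E_f$ is null. We answer Problem
1 in the affirmative down to $\delta=Q^{-\kappa}$, for a small absolute
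constant $\kappa$. The best conceivable range is $\delta\ge Q^{-1+\ve}$,
and we do not reach it; see \S\ref{final}.

\subsection{Statement of results}

There is an absolute constant $\kappa\in(0,1/2)$ for which all of the
following statements hold.

\subsubsection{The counting theory}

\begin{theorem}\label{t1}
Let $f$ be admissible on a compact interval $I$. Then, uniformly for
$Q^{-\kappa}\le\delta\le1$,
$$
N_f(Q,\delta,I)\ =\ \frac{18}{\pi^4}\,|I|\,\delta\,Q^2\,\big(1+O(Q^{-\kappa})\big)\,.
$$
The implied constant depends only on $f$ and $I$.
\end{theorem}

The mean gap between these points has order $1/(\delta Q^2)$. The next
result says that they are spread out on this scale. We write $B(x,r)$
for the interval $(x-r,x+r)$.

\begin{theorem}\label{t2}
Let $f$ be admissible on a compact interval $I$. There are constants
$c_0,C_0>0$ such that for every interval $J\subset I$, all $Q\ge Q_0(J)$
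and all $Q^{-\kappa}\le\delta\le1$,
$$
\Big|\,J\ \cap\!\!\bigcup_{(a/b,\,c/d)\in\cR_f(Q,\delta,I)}\!\!
B\Big(\frac ab,\frac{C_0}{\delta Q^2}\Big)\Big|\ \ge\ c_0\,|J|\,.
$$
\end{theorem}

\subsubsection{The Lebesgue theory}

Once $\psi_i(h)$ reaches $1/h$, the corresponding inequality in
(\ref{system}) is soluble with positive probability at each scale. The
criterion therefore involves the truncated functions
$$
\psi_*(h):=\min\{\psi_1(h),\psi_2(h),1/h\}\,,\qquad
\psi^*(h):=\min\big\{\max\{\psi_1(h),\psi_2(h)\},1/h\big\}\,.
$$
Let $|\cdot|_{\cC_f}$ denote arc length measure.

\begin{theorem}\label{t3}
Let $I_0$ be an interval, let $f\in C^{(3)}(I_0)$, and suppose that $E_f$
has Lebesgue measure zero. For any approximating functions
$\psi_1,\psi_2$,
$$
|\cC_f\cap\cW(\psi_1,\psi_2)|_{\cC_f}=
\begin{cases}
\text{\sc Zero}&\text{if }\ \sum_{h=1}^\infty h\,\psi_*(h)\,\psi^*(h)<\infty\,,\\[1ex]
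\text{\sc Full}&\text{if }\ \sum_{h=1}^\infty h\,\psi_*(h)\,\psi^*(h)=\infty\,.
\end{cases}
$$
\end{theorem}

The theorem applies to every non-constant analytic $f$ that is not a
M\"obius map. For example, the inequality
$$
\max\Big\{\Big|x-\frac ab\Big|,\ \Big|x^2-\frac cd\Big|\Big\}<\frac1{h^2(\log h)^{\beta}}
$$
has infinitely many solutions for almost all $x$ if $\beta\le1/2$, and
for almost no $x$ if $\beta>1/2$. On the line $y=x$ the threshold is
$\beta=1$, so the hypothesis on $E_f$ cannot be dropped.

\subsubsection{The Hausdorff theory}

Let $\cH^s$ denote $s$--dimensional Hausdorff measure.

\begin{theorem}\label{t4}
Let $0<s<1$ and let $f\in C^{(3)}(I_0)$ satisfy $\cH^s(E_f)=0$. Let
$\psi_1,\psi_2$ be approximating functions. Suppose that either
$s>1-\kappa/2$, or $\psi^*(h)\ge h^{-1-\kappa}$ for all large $h$. Then
$$
\cH^s\big(\cC_f\cap\cW(\psi_1,\psi_2)\big)=
\begin{cases}
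0&\text{if }\ \sum_{h=1}^\infty h^{2-s}\,\psi_*(h)^s\,\psi^*(h)<\infty\,,\\[1ex]
\infty&\text{if }\ \sum_{h=1}^\infty h^{2-s}\,\psi_*(h)^s\,\psi^*(h)=\infty\,.
\end{cases}
$$
\end{theorem}

For power functions, Theorems \ref{t3} and \ref{t4} give the following
formula.

\begin{corollary}
Let $f\in C^{(3)}(I_0)$ with $E_f$ countable, and let
$\psi_i(h)=h^{-v_i}$, where $1\le\min(v_1,v_2)\le1+\kappa$. Then
$$
\dim\,\cC_f\cap\cW(\psi_1,\psi_2)\ =\ \frac{3-\min(v_1,v_2)}{1+\max(v_1,v_2)}\,.
$$
\end{corollary}

\noindent{\em Remark.} Our main external input is the effective
equidistribution theorem of Lindenstrauss, Mohammadi \& Wang \cite{LMW}.
It applies to a short arc of the curve unless an associated pair of
lattices lies close to a periodic orbit. We show that each such
exceptional arc produces a rational point very close to the curve. An
elementary bound with any positive power of $\delta$ shows that these
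points are rare, and the weak bound is thereby upgraded to an asymptotic
formula.

The passage from Farey fractions to lattices is standard, see
\cite{EM,M}. The approximation of a curve by short unipotent orbits
follows Shah \cite{Sh}. Effective equidistribution was used in metric
Diophantine approximation by Chow \& Yang \cite{CY}.

\section{Preliminaries}

Until the end of \S\ref{pf2}, $f$ is admissible on a compact interval
$I$. After replacing $f$ by $-f$ if necessary, we assume that $f'>0$.
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ may depend on $f$ and
$I$, but those occurring in exponents are absolute.

\subsection{A weak upper bound}

Estimates of the following kind are due to Huxley \cite{H2}, as is the
idea of using cross-ratios to place neighbouring points on a M\"obius
curve. We give a short proof which uses only three derivatives. The
value of the exponent is unimportant.

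\begin{lemma}\label{weak}
If $Q^{-2}\le\delta\le1$, then $N_f(Q,\delta,I)\ll\delta^{1/10}Q^2$.
\end{lemma}

\noindent{\em Proof.} For a real matrix
$\gamma=\left(\begin{smallmatrix}\gamma_1&\gamma_2\\ \gamma_3&\gamma_4\end{smallmatrix}\right)$
put
$$
G(x):=\gamma_3x+\gamma_4\,,\qquad F(x):=G(x)f(x)-\gamma_1x-\gamma_2\,.
$$
The Wronskian of $1,x,f,xf$ is $3f''^2-2f'f'''$, which does not vanish.
After cutting $I$ into finitely many pieces, we may therefore assume
that $|I|\le1$ and that
\begin{equation}\label{wron}
\|\gamma\|\ \ll\ \max_{0\le i\le3}|F^{(i)}(\zeta_i)|
\qquad\text{for all $\gamma$ and all }\zeta_0,\dots,\zeta_3\in I\,.
\end{equation}
By the trivial bound we may assume that $\delta$ is small. A point of
$\cR_f(Q,\delta,I)$ is then determined by its abscissa.

Put $L:=\delta^{-1/10}$. Discard the $O(Q^2/L)$ points with
$b<Q/\sqrt L$, and let $\cP$ be the set of abscissae of the remaining
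points. It suffices to derive a contradiction from the assumption
$\#\cP\ge|I|Q^2/L$. Bisecting repeatedly and keeping the half with more
points, we find intervals $I=J_0\supset J_1\supset\dots\supset J_m$ with
$|J_{j-1}|=2|J_j|$ and
$$
\#(\cP\cap J_j)\ge|J_j|\,Q^2/L\,,\qquad 4L/Q^2\le|J_m|<8L/Q^2\,.
$$

To a point $(x,y)=(a/b,c/d)$ attach the column vectors $v=(a,b)$ and
$v'=(c,d)$. Then
\begin{equation}\label{det}
\det(\gamma v,v')\ =\ -bd\,\big(F(x)+G(x)(y-f(x))\big)\,.
\end{equation}
We say that the point \emph{lies on} $\gamma$ if this quantity is zero.

\medskip

{\bf Step 1.} \emph{There is an integer matrix $\gamma$ with
$0<|\det\gamma|\ll L^6$ on which all the points above $\cP\cap J_m$
lie.}

Label these points $(x_i,y_i)$, and for $i\ne j$ put
$$
D_{ij}:=\det(v_i,v_j)=b_ib_j(x_i-x_j)\,,\qquad
D'_{ij}:=\det(v_i',v_j')=d_id_j(y_i-y_j)\,.
$$
Since $Q^{-2}\le|x_i-x_j|\le8L/Q^2\le8\delta L$, we have
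\begin{equation}\label{slope}
y_i-y_j=f'(x_1)(x_i-x_j)\big(1+O(\delta L)\big)\,.
\end{equation}
Thus $D_{ij}$ and $D'_{ij}$ are non-zero integers of size $O(L)$. Define
$\gamma$ by
$$
\gamma v:=D'_{23}D_{13}\det(v,v_2)\,v_1'+D'_{13}D_{23}\det(v_1,v)\,v_2'\,.
$$
The first three points lie on $\gamma$, and
$\det\gamma=D_{12}D_{13}D_{23}D'_{12}D'_{13}D'_{23}$. For any fourth
point,
$$
\det(\gamma v_4,v_4')=D_{14}D_{23}D'_{13}D'_{24}-D_{13}D_{24}D'_{14}D'_{23}\,.
$$
Both products are $O(L^4)$, and by (\ref{slope}) their ratio is
$1+O(\delta L)$. Their difference is an integer of size
$O(\delta L^5)=O(\delta^{1/2})$, so it is zero.

\medskip

{\bf Step 2.} \emph{The same matrix serves for all the larger
intervals.}

Suppose that all the points above $\cP\cap J_j$ lie on $\gamma$. For such
a point $\gamma v=kv'$, where $k$ is an integer dividing $\det\gamma$,
because $v$ and $v'$ are primitive. Hence, by (\ref{det}),
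\begin{equation}\label{small}
G(x)=kd/b\ll L^{13/2}\,,\qquad F(x)\ll\ve:=L^{13/2}\,\delta\,Q^{-2}
\qquad(x\in\cP\cap J_j)\,.
\end{equation}
The set $\cP\cap J_j$ is $Q^{-2}$--separated and has at least
$|J_j|Q^2/L\ge4$ elements. It therefore contains four points at mutual
distances at least $\sigma:=|J_j|/(6L)$. The mean value theorem for
divided differences gives points $\zeta_i\in J_j$ with
$F^{(i)}(\zeta_i)\ll\ve\sigma^{-i}$ for $0\le i\le3$. By (\ref{wron}),
\begin{equation}\label{gam}
\|\gamma\|\ll\ve\sigma^{-3}\,.
\end{equation}
In particular $F'''\ll\ve\sigma^{-3}$ throughout $I$.

Let $j\ge1$. Integrating three times, we find that $F\ll\ve L^3$ on
$J_{j-1}$. Since $G$ is linear, (\ref{small}) gives $G\ll L^{15/2}$ on
$J_{j-1}$. For any point above $\cP\cap J_{j-1}$, the integer (\ref{det})
is thus $O(\delta L^{19/2})=O(\delta^{1/20})$, and so it vanishes.

\medskip

By induction the hypothesis of Step 2 holds for $j=0$. In that case
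(\ref{gam}) reads $\|\gamma\|\ll\ve L^3\le\delta^{1/20}$. For small
$\delta$ this is impossible, as $\gamma$ is a non-zero integer matrix.
\eop

\subsection{Pairs of lattices}\label{lat}

Let $X:=\SL_2(\R)/\SL_2(\Z)$ be the space of unimodular lattices in
$\R^2$, and let $\mu$ be the invariant probability measure on
$X\times X$. A single matrix acts on $X\times X$ diagonally. Put
$$
\sg(Y):=\begin{pmatrix}Y^{1/2}&0\\0&Y^{-1/2}\end{pmatrix},\qquad
\su(r):=\begin{pmatrix}1&r\\0&1\end{pmatrix},\qquad
\Lambda_Y(y):=\sg(Y)\su(y)\Z^2\,.
$$
The \emph{slope} of a vector $(\xi,\eta)$ with $\eta>0$ is
$p:=\xi/\eta$. The primitive vectors of $\Lambda_Y(y)$ with $\eta>0$
correspond bijectively to the fractions $a/b$, through
\begin{equation}\label{dict}
\eta=b/\sqrt Y\,,\qquad p=Y(y-a/b)\,.
\end{equation}

Let $\alpha(\Lambda)$ be the reciprocal of the length of a shortest
non-zero vector of $\Lambda$, and put
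$\alpha(\Lambda,\Lambda'):=\alpha(\Lambda)+\alpha(\Lambda')$. This
function is at least $1$ on $X\times X$ and has compact sublevel sets.
Fix a large absolute integer $l$. For $\varphi\in C_c^\infty(X\times X)$,
let $\|\varphi\|$ be the maximum of $\alpha^l$ on the support of
$\varphi$, multiplied by the largest supremum norm of a Lie derivative of
$\varphi$ of order at most $l$. This dominates the Sobolev norm used in
\cite{LMW}. The following is the case $\Gamma=\SL_2(\Z)\times\SL_2(\Z)$
of \cite[Theorem 1.1]{LMW}.

\begin{thlmw}
There are absolute constants $A,\kappa_1>0$ with the following property.
Let $\cK\subset X\times X$ be compact, and let $z\in\cK$,
$R\ge R_0(\cK)$ and $S\ge R^A$. Then at least one of the following holds.
\begin{itemize}
\item[\rm(i)] For every $\varphi\in C_c^\infty(X\times X)$,
$$
\int_0^1\varphi\big(\sg(S)\su(r)z\big)\,dr=\mu(\varphi)+O\big(R^{-\kappa_1}\|\varphi\|\big)\,.
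$$
\item[\rm(ii)] The point $z$ is within distance $R^A(\log S)^AS^{-1}$ of
a periodic orbit of the diagonally embedded $\SL_2(\R)$ of volume at most
$R$.
\end{itemize}
\end{thlmw}

Distances and volumes here come from a fixed right invariant Riemannian
metric. The periodic orbits have a well known description, of which we
need one consequence.

\begin{lemma}\label{per}
If $(\Lambda_1,\Lambda_2)$ lies on a periodic orbit of volume at most
$R$, then $\sqrt D\,\Lambda_1\subset\Lambda_2$ for some positive integer
$D\ll R$.
\end{lemma}

\noindent{\em Proof.} Write $\Lambda_i=g_i\Z^2$. The stabilizer
$g_1\SL_2(\Z)g_1^{-1}\cap g_2\SL_2(\Z)g_2^{-1}$ is a lattice in
$\SL_2(\R)$, so $g_2^{-1}g_1$ commensurates $\SL_2(\Z)$. Hence
$g_2^{-1}g_1=D^{-1/2}\gamma$, where $\gamma$ is an integer matrix with
coprime entries and determinant $D$. This gives the inclusion. By the
Smith normal form, the stabilizer is conjugate to $\Gamma_0(D)$. The
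volume of the orbit is proportional to the index of $\Gamma_0(D)$ in
$\SL_2(\Z)$, which is at least $D$.
\eop

Our test functions will be the sums
$$
Z_\Phi(\Lambda,\Lambda'):=\sum_{\substack{v\in\Lambda,\ v'\in\Lambda'\\ \text{primitive}}}\Phi(v,v')\,.
$$

\begin{lemma}\label{sieg}
Let $U\ge1$. Let $\Phi$ be a smooth function on $\R^2\times\R^2$,
supported where $U^{-1}\le|v|,|v'|\le U$, whose partial derivatives of
orders $0,\dots,l$ are bounded by $U$. Then
$Z_\Phi\in C_c^\infty(X\times X)$, and
$$
\|Z_\Phi\|+\|Z_\Phi^2\|\ll U^{O(1)}\,,\qquad
\mu(Z_\Phi)=\frac{36}{\pi^4}\iint\Phi(v,v')\,dv\,dv'\,.
$$
\end{lemma}

\noindent{\em Proof.} Suppose that $\Lambda$ has a primitive vector $v$
with $U^{-1}\le|v|\le U$. Every vector of $\Lambda$ independent of $v$
has length at least $1/|v|$, so $\alpha(\Lambda)\le U$. Hence
$\alpha\le2U$ on the support of $Z_\Phi$, and the sum has $O(U^8)$
non-zero terms. Termwise differentiation gives the bounds for the norms.
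The mean value is Siegel's formula for primitive vectors \cite{Si},
applied in each factor.
\eop

We also need a contraction inequality of the type introduced by Eskin,
Margulis \& Mozes \cite{EMM}.

\begin{lemma}\label{drift}
There is an absolute integer $M\ge2$ such that for all $\Lambda\in X$,
$$
\frac1M\sum_{j=0}^{M-1}\alpha\big(\sg(M)\su(j/M)\Lambda\big)\ \le\ \tfrac18\,\alpha(\Lambda)+4M\,.
$$
\end{lemma}

\noindent{\em Proof.} The matrices $\sg(M)\su(j/M)$ and their inverses
have norm at most $2\sqrt M$. This settles the case
$\alpha(\Lambda)\le2\sqrt M$.

Otherwise, let $w=|w|(\cos\theta,\sin\theta)$ be a shortest vector of
$\Lambda$. Its image $w_j$ is primitive and has length less than $1$, so
it is a shortest vector of the image lattice. Moreover
$$
|w_j|/|w|\ \ge\ \max\Big\{\sqrt M\,\Big|\cos\theta+\frac jM\sin\theta\Big|,\ \frac1{2\sqrt M}\Big\}\,.
$$
If $|\sin\theta|\le1/2$, the numbers $\cos\theta+(j/M)\sin\theta$ exceed
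$1/3$ in modulus. If not, they are $1/(2M)$--separated. In both cases the
mean of $|w|/|w_j|$ over $j$ is $O(M^{-1/2}\log M)$, which is less than
$1/8$ for large $M$.
\eop

\subsection{Ubiquitous systems}

Let $(x_i)$ be a countable family of points of $I$ with weights
$h_i\ge1$, such that only finitely many weights lie below any given
bound. Let $(\rho_t)$ be a sequence of positive numbers tending to zero.
The family is \emph{locally ubiquitous} in $I$ relative to $(\rho_t)$ if
there is $c>0$ such that, for every interval $J\subset I$,
$$
\liminf_{t\to\infty}\ \Big|J\cap\bigcup_{h_i\le2^t}B(x_i,\rho_t)\Big|\ \ge\ c\,|J|\,.
$$
The next lemma is the one dimensional case of the ubiquity theorem of
Beresnevich \& Velani \cite{BV2}, in the form given in \cite[\S2]{B}. For
$s=1$ see also \cite{BDV}.

\begin{lemma}\label{ubi}
Suppose that the family is locally ubiquitous in $I$ relative to
$(\rho_t)$. Let $\Psi$ be an approximating function with
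$\Psi(2^{t+1})\le\frac12\Psi(2^t)$ for large $t$, and let $0<s\le1$. If
$\sum_t\Psi(2^t)^s/\rho_t=\infty$, then
$$
\cH^s\{x\in I:\ |x-x_i|<\Psi(h_i)\text{ for infinitely many }i\}=\cH^s(I)\,.
$$
\end{lemma}

\section{Equidistribution along the curve}

\begin{lemma}\label{equi}
There is an absolute constant $\kappa_0>0$ with the following property.
Let $\lambda\in C^{(1)}(I)$ be positive. For all $T\ge1$ and
$\varphi\in C_c^\infty(X\times X)$,
$$
\int_I\varphi\big(\Lambda_T(x),\,\Lambda_{\lambda(x)T}(f(x))\big)\,dx
\ =\ |I|\,\mu(\varphi)+O\big(T^{-\kappa_0}\|\varphi\|\big)\,.
$$
The implied constant depends only on $f$, $I$ and $\lambda$.
\end{lemma}

\noindent{\em Proof.} We may assume that $T$ is large.

\medskip

{\bf Step 1.} \emph{Short arcs are close to horocycles.} Put
$$
z_Y(x):=\big(\Lambda_Y(x),\,\Lambda_{Y/f'(x)}(f(x))\big)\,,
$$
so that $\sg(S)z_Y(x)=z_{SY}(x)$. When $x$ is replaced by $x+\tau$, the
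first lattice is multiplied by $\su(Y\tau)$. The second is multiplied by
$$
\sg\Big(\frac{f'(x)}{f'(x+\tau)}\Big)\,\su\Big(Y\,\frac{f(x+\tau)-f(x)}{f'(x)}\Big)
=\sg\big(1+O(\tau)\big)\,\su\big(O(Y\tau^2)\big)\,\su(Y\tau)\,.
$$
For an interval $J=[x,x+\ell]\subset I$ write $z_J:=z_{1/\ell}(x)$. Since
$\su(Sr)\sg(S)=\sg(S)\su(r)$, we obtain
\begin{equation}\label{horo}
z_{S/\ell}(x+r\ell)=\se\,\sg(S)\su(r)\,z_J\qquad(0\le r\le1,\ \ 1\le S\le1/\ell)\,,
\end{equation}
where $\se\in\SL_2(\R)\times\SL_2(\R)$ is within $O(S\ell)$ of the
identity.

\medskip

{\bf Step 2.} \emph{Most of $I$ is tiled by intervals $J$ with $z_J$ in a
fixed compact set.}

Let $Y\ge1$ and $0<\ve<1$. If $\alpha(\Lambda_Y(y))>1/\ve$, then
$|y-a/b|<\ve/(b\sqrt Y)$ for some fraction with $b<\ve\sqrt Y$. Within a
bounded interval, such $y$ form a set of measure $O(\ve^2)$. Since
$f'\asymp1$, it follows that $\int_I\alpha(z_Y(x))\,dx\ll1$.

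Divide $I$ into equal intervals of length $\asymp T^{-3/4}$, and call them
generation $0$. By (\ref{horo}) with $S=1$,
\begin{equation}\label{gen0}
\sum_{J\text{ of generation }0}|J|\,\alpha(z_J)\ \ll\ 1\,.
\end{equation}
Let $\cK:=\{\alpha\le64M\}$, with $M$ as in Lemma \ref{drift}. Given an
interval $J$ of generation $k$, we \emph{select} it if $z_J\in\cK$.
Otherwise we cut it into $M$ equal intervals $J'$, which belong to
generation $k+1$.

Apply (\ref{horo}) with $S=M$ and $r=j/M$. For large $T$, the element
$\se$ changes $\alpha$ by a factor of at most $2$. So if $J$ is not
selected, Lemma \ref{drift} gives
$$
\frac1M\sum_{J'}\alpha(z_{J'})\ \le\ \tfrac14\,\alpha(z_J)+16M\ \le\ \tfrac12\,\alpha(z_J)\,.
$$
Together with (\ref{gen0}), this shows that the intervals of generation
$k$ have total length $O(2^{-k})$. We stop at the first generation whose
intervals are shorter than $T^{-7/8}$, and discard that generation. The
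discarded set has measure $O(T^{-\kappa_2})$ with an absolute
$\kappa_2>0$. The rest of $I$ is tiled by the selected intervals. Their
lengths take $O(\log T)$ values $\ell$, all with
$T^{-7/8}\le\ell\ll T^{-3/4}$.

\medskip

{\bf Step 3.} \emph{Few selected intervals are close to a periodic
orbit.}

Put $R:=T^{1/(8A+320)}$ and $\ve:=R^{-30}$. For each selected interval
$J=[x,x+\ell]$ we apply Theorem LMW with $z=z_J$ and
$S=T\ell\ge R^{A+40}$. Call $J$ \emph{exceptional} if (ii) holds. The
distance in (ii) is then at most $\ve$, since $T$ is large.

Fix $\ell$, put $Y:=1/\ell$, and note that $\ve\ge1/Y$. If $J$ is
exceptional, then $z_J=(\se_1\Lambda_1,\se_2\Lambda_2)$, where the
$\se_i$ are within $O(\ve)$ of the identity and $(\Lambda_1,\Lambda_2)$
is as in Lemma \ref{per}. Since $z_J\in\cK$, there is a vector
$v=(\xi,\eta)\in\Lambda_Y(x)$ with $\eta\ge1$ and $|v|\ll1$. The vector
$$
v'=(\xi',\eta'):=\sqrt D\,\se_2\se_1^{-1}v
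$$
belongs to $\Lambda_{Y/f'(x)}(f(x))$. We have $0<\eta'\ll\sqrt R$, and
the two slopes satisfy $p\ll1$ and $p'=p+O(\ve)$.

Apply (\ref{dict}) to the primitive vectors in the directions of $v$ and
$v'$. We obtain fractions with $b,d\ll\sqrt{RY}$ and
$$
x-\frac ab=\frac pY\,,\qquad f(x)-\frac cd=\frac{f'(x)\,p'}Y\,.
$$
Apart from $O(1)$ intervals $J$ near the ends of $I$, we have
$a/b\in I$, and Taylor's formula gives
$$
f\Big(\frac ab\Big)-\frac cd=\frac{f'(x)(p'-p)}{Y}+O(Y^{-2})\ \ll\ \frac{\ve}{Y}\,.
$$
Thus $(a/b,c/d)\in\cR_f(Q_1,\delta_1,I)$, with $Q_1^2\asymp RY$ and
$\delta_1\asymp R\ve=R^{-29}$. Each point arises from $O(1)$ intervals of
length $\ell$, because $|x-a/b|\ll\ell$. By Lemma \ref{weak}, the number
of exceptional intervals of length $\ell$ is
$$
\ll\ 1+R^{-29/10}\,RY\ \ll\ Y/R\,.
$$
Summing over $\ell$, we see that the exceptional intervals have total
length $O(R^{-1}\log T)$.

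\medskip

{\bf Step 4.} \emph{Conclusion.} Let $J=[x,x+\ell]$ be selected and not
exceptional. Put
$$
\varphi_J(\Lambda,\Lambda'):=\varphi\big(\Lambda,\ \sg(\lambda(x)f'(x))\Lambda'\big)\,.
$$
Then $\mu(\varphi_J)=\mu(\varphi)$ and $\|\varphi_J\|\ll\|\varphi\|$. The
function $\lambda f'$ varies by $O(\ell)$ on $J$, and
$S\ell=T\ell^2\ll T^{-1/2}$. By (\ref{horo}), the integrand of the lemma
at the point $x+r\ell$ therefore equals
$$
\varphi_J\big(\sg(S)\su(r)z_J\big)+O\big(T^{-1/2}\|\varphi\|\big)\,.
$$
By (i), its mean over $J$ is
$\mu(\varphi)+O\big((R^{-\kappa_1}+T^{-1/2})\|\varphi\|\big)$. We sum
over these intervals, and estimate trivially on the discarded and the
exceptional ones.
\eop

\section{Proof of Theorem \ref{t1}}

We may assume that $Q$ is large. Put $T:=Q^2$ and $\omega:=Q^{-\kappa}$,
so that $\omega\le\delta\le1$. Let $k\ge0$ be a smooth function with
integral $1$, supported in $[-\omega^3,\omega^3]$. Choose smooth functions
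$w^\pm$ and $\chi^\pm$ such that
$$
\mathbf 1_{[2\omega,1-\omega]}\le w^-\le\mathbf 1_{[\omega,1]}\,,\qquad
\mathbf 1_{[2\omega,1]}\le w^+\le\mathbf 1_{[\omega,1+\omega]}\,,
$$
$$
\mathbf 1_{|p|\le\delta(1-2\omega)}\le\chi^-(p)\le\mathbf 1_{|p|\le\delta(1-\omega)}\,,\qquad
\mathbf 1_{|p|\le\delta(1+\omega)}\le\chi^+(p)\le\mathbf 1_{|p|\le\delta(1+2\omega)}\,.
$$
We can arrange that all derivatives of order at most $l$ are
$\ll\omega^{-O(1)}$. For vectors $v,v'$ with second coordinates
$\eta,\eta'>0$ and slopes $p,p'$, put
$$
\Phi^\pm(v,v'):=k(p)\,\chi^\pm(p')\,w^\pm(\eta)\,w^\pm(\eta')\,,
$$
and let $\Phi^\pm$ vanish elsewhere. Lemma \ref{sieg} applies with
$U\ll Q^{O(\kappa)}$. Since $dv=\eta\,dp\,d\eta$,
$$
\mu(Z_{\Phi^\pm})=\frac{36}{\pi^4}\cdot\frac12\cdot\frac{2\delta}{2}\,\big(1+O(\omega)\big)
=\frac{18}{\pi^4}\,\delta\,\big(1+O(\omega)\big)\,.
$$
We take the absolute constant $\kappa$ so small that
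$T^{-\kappa_0}\|Z_{\Phi^\pm}\|\ll\omega^2$. Lemma \ref{equi} with
$\lambda=1$ then gives
\begin{equation}\label{Npm}
N^\pm:=T\int_IZ_{\Phi^\pm}\big(\Lambda_T(x),\Lambda_T(f(x))\big)\,dx
=\frac{18}{\pi^4}\,|I|\,\delta\,Q^2\big(1+O(\omega)\big)\,.
\end{equation}
On the other hand, by (\ref{dict}),
$$
N^\pm=\sum_{a/b,\ c/d}w^\pm\Big(\frac bQ\Big)w^\pm\Big(\frac dQ\Big)
\int_I T\,k\big(T(x-a/b)\big)\,\chi^\pm\big(T(f(x)-c/d)\big)\,dx\,.
$$
The terms with $a/b$ within $1/T$ of an endpoint of $I$ contribute $O(1)$.
In every other non-zero term $a/b\in I$, and the factor involving $k$ has
integral $1$. On the support of that factor,
$$
T\big(f(x)-c/d\big)=T\big(f(a/b)-c/d\big)+O(\omega^3)\,,
$$
and the error is less than $\delta\omega$ for large $Q$.

Finally, $\cR_f(Q,\delta,I)$ has $O(\omega^2Q^2)$ points with
$\min\{b,d\}<2\omega Q$, since either coordinate of a point determines the
other up to $O(1)$ possibilities. Therefore
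$$
N^--O(1)\ \le\ N_f(Q,\delta,I)\ \le\ N^++O(\omega^2Q^2)\,.
$$
As $1\le\omega^2Q^2\le\omega\delta Q^2$, the theorem follows from
(\ref{Npm}).
\eop

\section{Proof of Theorem \ref{t2}}\label{pf2}

Put $T:=Q^2\min\{1,\min_If'\}$, $\ve:=c_1\delta$ and $L:=1/\ve$. The
constant $c_1\le1/8$ is chosen so that
$$
\ve\,T^{-1}\max_If'\ \le\ \tfrac12\,\delta\,Q^{-2}\,.
$$
Fix non-zero smooth functions $w$ and $k$ with values in $[0,1]$,
supported in $[1/2,1]$ and $[-1,1]$ respectively. With the notation of the
previous section, put
$$
\Phi(v,v'):=w(\eta)\,w(\eta')\,k(p/L)\,k\big((p-p')/\ve\big)\,,\qquad Z:=Z_\Phi\,.
$$
Lemma \ref{sieg} applies with $U\ll Q^{O(\kappa)}$. Since $L\ve=1$, the
mean $\mu(Z)$ is a positive absolute constant.

\medskip

{\bf Step 1.} \emph{We have $\mu(Z^2)\ll1$.}

Fix $\Lambda,\Lambda'\in X$. By the invariance of $\mu$, it is enough to
bound the mean of $Z(\Lambda,\su(\theta)\sg(\sigma)\Lambda')^2$ over the
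rectangle $1\le\sigma\le2$, $0\le\theta\le L$, uniformly in $\Lambda$ and
$\Lambda'$. The matrix $\su(\theta)\sg(\sigma)$ sends $(p',\eta')$ to
$(\sigma p'+\theta,\eta'/\sqrt\sigma)$.

Let $P$ be the set of slopes in $[-L,L]$ of primitive vectors of $\Lambda$
with $0<\eta\le1$. Let $P'$ be the set of slopes in $[-3L,3L]$ of
primitive vectors of $\Lambda'$ with $0<\eta'\le\sqrt2$. Independent
vectors of a unimodular lattice have determinant at least $1$ in modulus.
Hence both sets are $\frac12$--separated and have $O(L)$ elements.
Moreover,
$$
Z(\Lambda,\su(\theta)\sg(\sigma)\Lambda')\ \le\
\#\{(p,p')\in P\times P':\ |\sigma p'+\theta-p|\le\ve\}\,.
$$
We square this and integrate over the rectangle. The diagonal terms
contribute $O(L^2\ve)=O(L)$.

Suppose that two distinct pairs $(p_1,p_1')$ and $(p_2,p_2')$ satisfy the
inequality for the same $(\sigma,\theta)$. Since $2\ve\le1/4$, separation
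forces $p_1'\ne p_2'$, and
$$
|p_1-p_2|\le3\,|p_1'-p_2'|\,.
$$
So for given $p_1,p_1',p_2'$ there are $O(|p_1'-p_2'|)$ choices of $p_2$.
For each choice, the relevant $(\sigma,\theta)$ lie in a parallelogram of
area $4\ve^2/|p_1'-p_2'|$. The off-diagonal terms therefore contribute
$O(L^3\ve^2)=O(L)$. The rectangle has area $L$, and the claim follows.

\medskip

{\bf Step 2.} Apply Lemma \ref{equi} on the closure of $J$, with
$\lambda=1/f'$, to both $Z$ and $Z^2$. If the absolute constant $\kappa$
is small enough, the error terms tend to zero as $Q\to\infty$, uniformly
in $\delta$. By the Cauchy--Schwarz inequality, for $Q\ge Q_0(J)$,
$$
\big|\{x\in J:\ Z(z_T(x))>0\}\big|\ \ge\
\frac{\big(\int_JZ(z_T(x))\,dx\big)^2}{\int_JZ(z_T(x))^2\,dx}\ \ge\ 2c_0\,|J|\,,
$$
where $c_0>0$ does not depend on $J$.

If $Z(z_T(x))>0$, then (\ref{dict}) gives fractions with $b,d\le Q$ such
that
$$
x-\frac ab=\frac pT\,,\qquad f(x)-\frac cd=\frac{f'(x)\,p'}{T}\,,\qquad
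|p|\le L\,,\qquad|p-p'|\le\ve\,.
$$
Unless $x$ is within $L/T$ of an endpoint of $I$, we have $a/b\in I$ and,
for large $Q$,
$$
\Big|f\Big(\frac ab\Big)-\frac cd\Big|\ \le\ \frac{f'(x)\,\ve}{T}+O\Big(\frac{L^2}{T^2}\Big)\ <\ \frac\delta{Q^2}\,.
$$
Thus $(a/b,c/d)\in\cR_f(Q,\delta,I)$ and
$|x-a/b|\le L/T\ll1/(\delta Q^2)$. The excluded neighbourhoods of the
endpoints have measure less than $c_0|J|$ for large $Q$.
\eop

\section{Proofs of Theorems \ref{t3} and \ref{t4}}

We prove the two theorems together, Theorem \ref{t3} being the case
$s=1$. On halving $\kappa$, we may assume that Theorems \ref{t1} and
\ref{t2} hold for all $Q^{-2\kappa}\le\delta\le1$.

At a zero of $f'$ outside $E_f$ we have $f''\ne0$, so there are only
countably many such zeros. Hence, up to a set of $\cH^s$ measure zero,
$I_0$ is a countable union of interiors of compact intervals $I$ on which
$f$ is admissible. We work on one such interval. The map
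$x\mapsto(x,f(x))$ is bi-Lipschitz, so it suffices to study
$$
W:=\{x\in I:\ (x,f(x))\in\cW(\psi_1,\psi_2)\}\,.
$$
Put $\delta_*(t):=2^t\psi_*(2^t)$ and $\delta^*(t):=2^t\psi^*(2^t)$, so
that $\delta_*(t)\le\delta^*(t)\le1$. Since $\psi_*$ and $\psi^*$ are
monotonic, the series in the theorems converges if and only if
\begin{equation}\label{dyad}
\sum_{t}4^{t(1-s)}\,\delta_*(t)^s\,\delta^*(t)
\end{equation}
does. We shall also use the fact that
\begin{equation}\label{tail}
\sum_{t:\ \delta^*(t)<2^{-\kappa t}}4^{t(1-s)}\,2^{-\kappa t}\ <\ \infty\,.
\end{equation}
Indeed, either $s>1-\kappa/2$, or the sum has only finitely many terms.

\subsection{The convergence case}

Suppose that (\ref{dyad}) converges. Then $\delta_*(t)<1$ for large $t$,
so that $\psi_*(2^t)=\min_i\psi_i(2^t)$. Let $I'$ be a compact interval in
the interior of $I$. Let $W_t$ be the set of $x\in I'$ for which
(\ref{system}), with $y=f(x)$, has a solution with
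$2^t\le h<Q:=2^{t+1}$.

The stronger of the two inequalities in (\ref{system}) confines $x$ to an
interval of length $O(\delta_*(t)4^{-t})$. This interval depends on only
one of the two fractions, so $O(Q^2)$ such intervals cover $W_t$.

If $\delta^*(t)$ is less than a suitable positive constant and $t$ is
large, we can do better. Every solution then has $a/b\in I$ and
$$
|f(a/b)-c/d|\ \ll\ \delta^*(t)\,Q^{-2}\,,
$$
so Theorem \ref{t1} bounds the number of solutions. In both cases $W_t$ is
covered by
$$
O\big(4^t\max\{\delta^*(t),2^{-\kappa t}\}\big)
$$
intervals of length $O(\delta_*(t)4^{-t})$. By (\ref{tail}) and the
convergence of (\ref{dyad}), the sum over $t$ of the $s$--th powers of all
these lengths is finite. Every point of $W\cap I'$ lies in infinitely many
of the sets $W_t$. Hence $\cH^s(W\cap I')=0$, and so $\cH^s(W)=0$.

\subsection{The divergence case}

We use the larger approximating function to select the rational points,
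and the smaller one to define the intervals around them. This device is
taken from Beresnevich \& Velani \cite{BV}.

Suppose that (\ref{dyad}) diverges. By (\ref{tail}), it still diverges
when restricted to those $t$ with $\delta^*(t)\ge2^{-\kappa t}$. The
inverse function of $f$ is admissible, so we may interchange the two
coordinates if necessary. We can therefore assume that (\ref{dyad})
diverges when restricted to
$$
\cT:=\{t:\ \delta^*(t)\ge2^{-\kappa t},\ \ \psi_1(2^t)\le\psi_2(2^t)\}\,.
$$
Consider all the rational points $(a/b,c/d)$ with $a/b\in I$ and
\begin{equation}\label{res}
\Big|f\Big(\frac ab\Big)-\frac cd\Big|<\frac{\psi_2(h)}{2h}\,.
\end{equation}
To each of them attach the point $a/b$ of $I$ and the weight $h$. For
$t\in\cT$, every point of $\cR_f(2^t,\frac12\delta^*(t),I)$ satisfies
(\ref{res}), since $\psi_2$ is non-increasing. Put
$$
\rho_t:=\frac{2C_0}{\delta^*(t)\,4^t}\qquad(t\in\cT)\,.
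$$
For large $t\notin\cT$ put $\rho_t:=\rho_{t'}$, where $t'$ is the largest
element of $\cT$ below $t$. Then $\rho_t\to0$. By Theorem \ref{t2}, our
family is locally ubiquitous in $I$ relative to $(\rho_t)$.

Now let
$$
\Psi(h):=\frac{\psi_*(h)}{2h\,\max\{1,\max_I|f'|\}}\,.
$$
Then $\Psi(2^{t+1})\le\frac12\Psi(2^t)$, and
$$
\sum_t\frac{\Psi(2^t)^s}{\rho_t}\ \gg\ \sum_{t\in\cT}4^{t(1-s)}\,\delta_*(t)^s\,\delta^*(t)\ =\ \infty\,.
$$
If $x\in I$, $|x-a/b|<\Psi(h)$ and (\ref{res}) holds, then $(x,f(x))$
satisfies (\ref{system}) by the mean value theorem. Lemma \ref{ubi}
therefore gives $\cH^s(W)=\cH^s(I)$. This is full Lebesgue measure when
$s=1$, and it is infinite when $s<1$.
\eop

\section{Final remarks: the range of $\delta$}\label{final}

Our constant $\kappa$ is determined by the constants of Theorem LMW, and
we have not tried to compute it. No such theorem can hold with
$\kappa>1$. Indeed, $f(x)=x^2$ is admissible on $[1,2]$, and its graph
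contains the $\gg Q$ points $(a/b,a^2/b^2)$ with $b\le\sqrt Q$. So
(\ref{guess}) fails for this curve when $\delta=o(1/Q)$. The following
question remains open.

\medskip

\noindent{\bf Problem 3\,:} For smooth admissible $f$, does (\ref{guess})
hold throughout the range $Q^{-1+\ve}\le\delta\le1$?

\medskip

A larger range would not change Theorem \ref{t3}, for which any positive
$\kappa$ is enough. If it were obtained in both Theorem \ref{t1} and
Theorem \ref{t2}, it would extend Theorem \ref{t4} and the dimension
formula accordingly.

\begin{thebibliography}{99}

\bibitem{B} V. Beresnevich, Rational points near manifolds and metric
Diophantine approximation, {\em Ann. of Math.} 175 (2012), 187--235.

\bibitem{BDV} V. Beresnevich, D. Dickinson and S. Velani, Diophantine
approximation on planar curves and the distribution of rational points,
{\em Ann. of Math.} 166 (2007), 367--426.

\bibitem{BV} V. Beresnevich and S. Velani, A note on simultaneous
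Diophantine approximation on planar curves, {\em Math. Ann.} 337 (2007),
769--796.

\bibitem{BV2} V. Beresnevich and S. Velani, Ubiquity and a general
logarithm law for geodesics, in {\em Dynamical systems and Diophantine
approximation}, S\'emin. Congr. 19, Soc. Math. France, 2009, 21--36.

\bibitem{CY} S. Chow and L. Yang, Effective equidistribution for
multiplicative Diophantine approximation on lines, {\em Invent. Math.} 235
(2024), 973--1007.

\bibitem{EM} N. D. Elkies and C. T. McMullen, Gaps in $\sqrt n$ mod $1$
and ergodic theory, {\em Duke Math. J.} 123 (2004), 95--139.

\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Upper bounds and
asymptotics in a quantitative version of the Oppenheim conjecture,
{\em Ann. of Math.} 147 (1998), 93--141.

\bibitem{FS} L. Fishman and D. Simmons, Unconventional height functions in
simultaneous Diophantine approximation, {\em Monatsh. Math.} 182 (2017),
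577--618.

\bibitem{Hua} J.-J. Huang, Rational points near planar curves and
Diophantine approximation, {\em Adv. Math.} 274 (2015), 490--515.

\bibitem{H1} M. N. Huxley, The rational points close to a curve,
{\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 21 (1994), 357--375.

\bibitem{H2} M. N. Huxley, The rational points close to a curve II,
{\em Acta Arith.} 93 (2000), 201--219.

\bibitem{H3} M. N. Huxley, The rational points close to a curve III,
{\em Acta Arith.} 113 (2004), 15--30.

\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, Effective
equidistribution for some one parameter unipotent flows, arXiv:2211.11099.

\bibitem{M} J. Marklof, Fine-scale statistics for the multidimensional
Farey sequence, in {\em Limit theorems in probability, statistics and
number theory}, Springer, 2013, 49--57.

\bibitem{Sh} N. A. Shah, Limiting distributions of curves under geodesic
flow on hyperbolic manifolds, {\em Duke Math. J.} 148 (2009), 251--279.

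\bibitem{Si} C. L. Siegel, A mean value theorem in geometry of numbers,
{\em Ann. of Math.} 46 (1945), 340--347.

\bibitem{VV} R. C. Vaughan and S. Velani, Diophantine approximation on
planar curves: the convergence theory, {\em Invent. Math.} 166 (2006),
103--124.

\bibitem{Y} L. Yang, Equidistribution of expanding translates of curves in
homogeneous spaces with the action of $(\mathrm{SO}(n,1))^k$,
{\em Acta Math. Sin. (Engl. Ser.)} 38 (2022), 205--224.

\end{thebibliography}

\end{document}
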